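\documentclass[12pt,a4paper]{amsart}
\usepackage[textwidth=15cm,textheight=22cm,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{openproblem}{Open problem}[section]
\newenvironment{dsproblem}[1]{\par\medskip\noindent
 \textbf{Problem #1.}\ \itshape}{\par\medskip}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\Ds}{\mathscr D_s}
\newcommand{\wP}{\omega_{\mathrm P}}
\newcommand{\dd}{\mathsf d}
\newcommand{\pair}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\title[Speed of equidistribution for holomorphic foliations]{Speed of
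equidistribution for generic holomorphic foliations and three problems
of Dinh--Sibony}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F75; Secondary 32U40, 37A30.}
\keywords{Holomorphic foliation, harmonic current, unique ergodicity,
rate of convergence, Poincar\'e mass.}

\begin{document}
\begin{abstract}
Consider a holomorphic foliation of a compact K\"ahler surface with no
directed positive closed current, whose singularities are nondegenerate
with eigenvalue ratios outside $\mathbb R_{>0}$. We prove that the
Nevanlinna averages of every leaf converge to a unique harmonic current
with speed $[-\log(1-r^2)]^{-\sigma}$, for some $\sigma>0$. This answers
Problem~2.2(ii) of Dinh and Sibony for generic foliations of $\PP^2$.
If closed currents are allowed, no speed holds in general.

We also answer their Problems~2.2(i) and~2.4 for singular sets of any
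dimension, on any compact complex manifold. The theorem on the speed does
not cover nodes or degenerate singularities.
\end{abstract}
\maketitle

\section{Introduction}

A hyperbolic leaf of a holomorphic foliation can be averaged over larger
and larger Poincar\'e disks. For a generic foliation of $\PP^2$ these
averages have a limit independent of the leaf, but the known proofs give
no speed. Dinh and Sibony \cite{DS} asked for one, together with two
related questions. Chen \cite{Chen} recently answered the three
questions under restrictions and listed the remaining cases as open
problems. We recall the questions, state our results, and say how far
they go.

\subsection{The three problems}

Let $M$ be a compact connected complex manifold with a Hermitian form
$\omega$. A foliation by curves $\F$ is given by a line bundle $T_\F$
and a nonzero morphism $\iota:T_\F\to TM$. The zero set of $\iota$ is
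the singular set $E$, and leaves are taken in $M\setminus E$.

A positive current $T$ of bidimension $(1,1)$ is \emph{directed} if it
is tangent to $\F$ on $M\setminus E$. There, the integral of a $2$-form
against $T$ is the integral of its leafwise quotient by $\omega$ against
the trace measure $T\wedge\omega$. The mass of $T$ is
$\|T\|=\pair T\omega$. We call $T$ \emph{harmonic} if moreover $dd^cT=0$
on $M$, where $dd^c=(i/\pi)\partial\bar\partial$.

Let $H$ be the union of the hyperbolic leaves. For $a\in H$, let
$\phi_a:\D\to H$ be a universal covering of the leaf with $\phi_a(0)=a$.
Put $L(r)=-\log(1-r^2)$. The Poincar\'e form is defined by
$\phi_a^*\wP=dd^cL(|\zeta|)$. The characteristic and the Nevanlinna
averages are
\[
 \mathcal T_a(r)=\int_\D\log^+\frac r{|\zeta|}\,\phi_a^*\omega,
 \qquad
 \tau_r^a=\frac1{\mathcal T_a(r)}(\phi_a)_*\Big[\log^+\frac r{|\zeta|}\Big].
\]
Dinh, Nguy\^en and Sibony \cite{DNS12} proved that, for linearizable
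singularities, an extremal harmonic current of mass one carried by $H$
is the limit of $\tau_r^a$ for almost every $a$. The questions of
\cite[Section~2]{DS} can be put as follows.

\begin{dsproblem}{2.2(i)}
Can linearizability be dropped from this theorem?
\end{dsproblem}
\begin{dsproblem}{2.2(ii)}
Can one estimate the speed of this convergence for some extremal current?
\end{dsproblem}
\begin{dsproblem}{2.4}
Does $\mathcal T_a(r)$ grow at least like $\log\frac1{1-r}$ on all
hyperbolic leaves?
\end{dsproblem}

In \cite{Chen}, the first and third questions are answered for $M$
K\"ahler and $E$ finite. For the second, a special foliation is
constructed on a product of two curves, with a closed limit current and
speed $1/L(r)$. Open problems~5.1 and~5.3 of that paper concern
positive-dimensional $E$. Open problem~5.2 asks for conditions that give
a speed $L(r)^{-\sigma}$ on a prescribed foliation, for instance on
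projective space or with a nonclosed limit.

\subsection{The three results}

Fix a smooth Hermitian norm $\|\cdot\|_0$ on $T_\F$, and put
$\Theta_0=dd^c\log\|e\|_0$ for local holomorphic frames $e$. This smooth
form represents $c_1(T_\F^*)$. Our main result is Theorem~\ref{B}.

\begin{maintheorem}[Problem 2.2(i)]\label{A}
Let $M$ and $E$ be arbitrary. Every harmonic current $T$ satisfies
\begin{equation}\label{eq:mass}
 \int_HT\wedge\wP\le\int_HT\wedge\Theta_0\le C\|T\|,
\end{equation}
with $C$ independent of $T$. If $T\neq0$ is extremal and carried by $H$,
then $\tau_r^a\to T/\|T\|$ for $(T\wedge\omega)$-almost every $a$.
\end{maintheorem}

\begin{maintheorem}[Problem 2.2(ii)]\label{B}
Let $(M,\omega)$ be a compact K\"ahler surface. Assume that
\begin{itemize}
\item[(H1)] at each singular point, the two eigenvalues are nonzero and
their ratio is not a positive real number;
\item[(H2)] no nonzero positive closed current is directed by $\F$.
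\end{itemize}
Then there is a unique harmonic current $T$ of mass one, and there are
$\sigma,C>0$ with the following property. If $S$ is a positive directed
current of mass one and $dd^cS$ is a measure of total variation
$\|dd^cS\|$, then for every $(1,1)$-form $\theta$ of class $C^1$,
\begin{equation}\label{eq:stability}
 |\pair{S-T}\theta|\le C\|dd^cS\|^\sigma\|\theta\|_{C^1}.
\end{equation}
All leaves are hyperbolic, and for every $a\in M\setminus E$ there is
$r_a<1$ such that
\begin{equation}\label{eq:rate}
 |\pair{\tau_r^a-T}\theta|\le
 \frac{C\|\theta\|_{C^1}}{[-\log(1-r^2)]^{\sigma}},\qquad r_a<r<1.
\end{equation}
On $\PP^2$, condition \textup{(H2)} holds as soon as \textup{(H1)} holds
and there is no invariant algebraic curve.
\end{maintheorem}

\begin{maintheorem}[Problem 2.4]\label{C}
Let $M$ and $E$ be arbitrary. There is $c_0>0$ such that every $a\in H$
satisfies $\mathcal T_a(r)\ge c_0L(r)-C_a$ for $0<r<1$, with $C_a$
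independent of $r$.
\end{maintheorem}

\subsection{Extent of the answers}

\emph{Problem 2.2(i).}
Theorem~\ref{A} settles both parts of \cite[Open problem~5.1]{Chen},
without a K\"ahler assumption.

\emph{Problem 2.2(ii).}
In each degree at least two, almost every foliation of $\PP^2$ has only
hyperbolic singularities (nonreal eigenvalue ratios) and no invariant
algebraic curve. This is due to Jouanolou and Lins Neto--Soares; see
\cite[Section~1]{DNS22}. Theorem~\ref{B} applies to all these foliations.
It gives the estimate requested in \cite[Open problem~5.2]{Chen} for a
nonclosed current, on every leaf, with a constant $C$ independent of the
leaf. Hypothesis (H1) also allows saddles with negative ratio,
linearizable or not. For those, even the uniqueness of $T$ seems to be new.

Our exponent is given in \eqref{eq:sigma}. It is small, and we do not
claim that it is optimal. Chen's example has exponent $1$ and violates
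(H2), so it is not a special case of Theorem~\ref{B}.
Proposition~\ref{prop:slow} shows that (H2) cannot simply be deleted:
for arbitrary foliations no speed can be prescribed.

\emph{Problem 2.4.}
Theorem~\ref{C} settles \cite[Open problem~5.3]{Chen} in its stronger form.

\subsection{Earlier work and proof strategy}

Theorems~\ref{A} and~\ref{C} are modest extensions of Chen's arguments.
The use of long flow disks, which \cite{Chen} traces to Brunella, and the
truncation of the metric potential come from there. We observe that the
flow estimate does not depend on the shape of $E$. We then reprove the
ergodic theorem along the lines of \cite{DNS12}, so that no hypothesis on
$E$ is inherited. For hyperbolic singularities on algebraic surfaces
satisfying (H2), the first inequality in \eqref{eq:mass} is known to be
an equality; see \cite{DDK}, where Nguy\^en's earlier work is discussed.

The results closest to Theorem~\ref{B} are the unique ergodicity theorems
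of Forn\ae ss--Sibony \cite{FS10} on $\PP^2$ and of
Dinh--Nguy\^en--Sibony \cite{DNS22} on K\"ahler surfaces. Both assume
hyperbolic singularities and are qualitative. For nonsingular
transversely conformal foliations, see Deroin--Kleptsyn \cite{DK}. We
keep the plan of \cite{FS05,FS10,DNS22}: a small self-intersection and
the Hodge--Riemann relations force the difference of two currents to be
nearly closed. Averaging over scales also occurs in \cite{DNS22}. The
absence of closed currents on $\PP^2$ is due to Brunella \cite{Br} when
the singularities are hyperbolic.

Three steps make this plan effective. First, we bound the regularized
self-intersection by the density ratios $r^{-2}\mu(B(x,r))$ of the trace
measure, using only Lelong--Jensen inequalities in the style of Skoda
\cite{Sk}. Second, Sullivan's duality \cite{Su} turns (H2) into a
leafwise flow that contracts area. With it we bound a directed current
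in terms of the $W^{-1,2}$ norm of its differential. Third, this bound
and an explicit barrier show that the density ratios decay like a power
of $1/|\log r|$, uniformly on $M$.

Vanishing of the Lelong number was proved by Nguy\^en \cite{Ng1} at
hyperbolic singularities, and by Chen \cite{Chen20} at linearizable
saddles under a periodicity assumption. Logarithmic mass estimates near
separatrices on projective surfaces appear in \cite{Ng2}.

Sections~\ref{sec:mass}, \ref{sec:rate} and~\ref{sec:growth} contain the
proofs of Theorems~\ref{A}, \ref{B} and~\ref{C}. The last of these uses
only Lemma~\ref{lem:phi}, so we may quote it in Section~\ref{sec:rate}.
Section~\ref{sec:open} lists what remains open.

\section{Finite Poincar\'e mass and arbitrary singular sets}\label{sec:mass}

We use two facts from \cite[Proposition~2.3 and Section~3]{DNS12}. In a
flow box, a harmonic current has the form
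$T=\int h_t[P_t]\,d\vartheta(t)$, with $h_t\ge0$ harmonic on the plaque
$P_t$. Also, the set $H$, the Poincar\'e norm $\|\cdot\|_{\mathrm P}$ of
curvature $-1$, and the coverings $\phi_a$ are measurable. Derivatives
of functions on $H$ are taken along leaves.

\begin{lemma}\label{lem:phi}
Put $\varphi=\log(\|\cdot\|_{\mathrm P}/\|\cdot\|_0)$ on $H$ and
$\varphi=-\infty$ elsewhere. Then $\varphi$ is bounded above, tends to
$-\infty$ uniformly near $E$, and satisfies $dd^c\varphi=\wP-\Theta_0$
on $H$.
\end{lemma}

\begin{proof}
Cover $M$ by finitely many coordinate balls, each relatively compact in
a larger ball with a frame $e$ such that $v=\iota(e)$ has $|Dv|\le C$.
Let $\Gamma$ be the complex flow of $v$ through a point $x\notin E$ of
the smaller ball. Since $(v\circ\Gamma)'=Dv\cdot(v\circ\Gamma)$,
integration along rays gives
\[
 e^{-C|\zeta|}\le\frac{|v(\Gamma(\zeta))|}{|v(x)|}\le e^{C|\zeta|},
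 \qquad |\Gamma(\zeta)-x|\le |v(x)|\,\frac{e^{C|\zeta|}-1}C.
\]
Hence $\Gamma$ avoids $E$ and is defined on the disk of radius
$R(x)=C^{-1}\log(1+c/|v(x)|)$, for a fixed $c>0$. Schwarz's lemma gives
$\|v(x)\|_{\mathrm P}\le2/R(x)$ when $x\in H$. This proves the first two
assertions. The third follows from
$\|\partial_\zeta\|_{\mathrm P}=2/(1-|\zeta|^2)$.
\end{proof}

\begin{lemma}\label{lem:stokes}
A harmonic current $T$ satisfies \eqref{eq:mass}. Moreover, let $u$ be a
bounded Borel function on $H$, of class $C^2$ along leaves, such that
$T\wedge du\wedge d^cu$ and $T\wedge dd^cu$ have finite mass on $H$.
Then $\int_HT\wedge dd^cu=0$.
\end{lemma}

\begin{proof}
Suppose first that $u$, extended by zero off $H$, vanishes near $E$. In
this case we only assume that the negative part of $T\wedge dd^cu$ has
finite mass. Let $\rho\ge0$ be smooth and supported in a flow box. By
Harnack's inequality, $dd^c(\rho T)=\int dd^c(\rho h_t)\,d\vartheta$ is
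a finite measure. Integration by parts on plaques gives
$\int\rho\,T\wedge dd^cu=\int u\,dd^c(\rho T)$. Sum over finitely many
$\rho$ whose sum is $1$ near the support of $u$. Since $dd^cT=0$, we get
$\int T\wedge dd^cu=0$.

Take $\chi$ smooth and convex, with $\chi=0$ on $(-\infty,0]$ and
$\chi'=1$ on $[1,\infty)$. The previous case applies to
$\chi(\varphi+n)$, for any real $n$, and gives
\[
 \int_H\chi'(\varphi+n)\,T\wedge\wP
 +\int_H\chi''(\varphi+n)\,T\wedge d\varphi\wedge d^c\varphi
 =\int_H\chi'(\varphi+n)\,T\wedge\Theta_0.
\]
Letting $n\to\infty$ proves \eqref{eq:mass}. Integrating over
$n\in[N,2N+1]$ shows that $T\wedge d\varphi\wedge d^c\varphi$ has mass
$O(N)$ on $\{-2N\le\varphi\le-N\}$. So for $\rho_N=\chi'(2+\varphi/N)$,
both $T\wedge d\rho_N\wedge d^c\rho_N$ and $T\wedge dd^c\rho_N$ have
mass $O(1/N)$. For general $u$, apply the first case to $\rho_Nu$,
estimate the mixed terms by Cauchy--Schwarz, and let $N\to\infty$.
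\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
It remains to prove the convergence. Scale $T$ so that $m=T\wedge\wP$ is
a probability measure. Let $p_t$ be the heat kernel at $0\in\D$ of
$\Delta_{\mathrm P}=dd^c/\wP$, and put
$D_tf(a)=\int_\D p_t\,(f\circ\phi_a)\,\wP$.

For bounded $f$ and $t>0$, the function $D_tf$ has bounded derivatives
in the Poincar\'e metric. Lemma~\ref{lem:stokes} gives
$\frac d{dt}\int D_tf\,dm=0$. Also $D_tf\to f$ almost everywhere as
$t\to0$, by Lebesgue differentiation on plaques. So $D_t$ is a strongly
continuous Markov semigroup on $L^1(m)$ that preserves $m$.

Suppose that $0\le f\le1$ is invariant. Then $u=D_1f$ satisfies
$\Delta_{\mathrm P}u=0$ almost everywhere, and Lemma~\ref{lem:stokes}
applied to $u^2$ gives $du=0$ almost everywhere. Applied to $u\psi$,
with $\psi$ smooth on $M$, it shows that $uT$ is harmonic. By
extremality, $u$ is constant. The ergodic theorem for semigroups
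\cite[Section~VIII.7]{DuS} therefore gives
$t^{-1}\int_0^tD_sf\,ds\to\int f\,dm$, almost everywhere and in $L^1$,
for all $f\in L^1(m)$.

Put $B_rf(a)=L(r)^{-1}\int\log^+(r/|\zeta|)\,(f\circ\phi_a)\,\wP$. We
have $\int_0^\infty p_s\,ds=\log(1/|\zeta|)$, and $p_s\le Ce^{-s/4}$ for
$s\ge1$. As $\log(1/r)\ge e^{-L(r)}/2$, it follows for $r$ near $1$ that
\[
 \log^+(r/|\zeta|)\le\int_0^{5L(r)}p_s(\zeta)\,ds.
\]
Hence $\limsup_{r\to1}B_r|f|\le5\|f\|_{L^1}$ almost everywhere. The
functions $f$ for which $B_rf\to\int f\,dm$ almost everywhere thus form
a closed subspace of $L^1(m)$. It contains the constants. By Jensen's
formula, it contains
$D_tg-D_\epsilon g=\Delta_{\mathrm P}\int_\epsilon^tD_sg\,ds$ for bounded
$g$. Averaging in $t$ and letting $\epsilon\to0$, we see that it is all
of $L^1(m)$. Finally,
\[
 \pair{\tau_r^a}\theta=\frac{B_r(\theta/\wP)(a)}{B_r(\omega/\wP)(a)}
 \longrightarrow\frac{\pair T\theta}{\|T\|}
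\]
for almost every $a$, simultaneously for a countable dense set of forms
$\theta$.
\end{proof}

\section{A uniform rate for a prescribed foliation}\label{sec:rate}

Until the end of the proof of Theorem~\ref{B}, $(M,\omega)$ is a
K\"ahler surface and (H1) holds. Hypothesis (H2) is mentioned wherever it
is used. The constants $c,C>0$ depend only on $(M,\omega,\F)$, and $\dd$
is the Riemannian distance.

By (H1) and the Briot--Bouquet theorem \cite[Section~7]{IY}, each
$p\in E$ has two smooth transverse separatrices. So there are coordinates
$x=(z,w)$ centered at $p$ in which $\F$ is generated by
\[
 v=z\,\partial_z+\lambda(x)\,w\,\partial_w,
\]
with $\lambda$ holomorphic and $\lambda(0)\notin[0,\infty)$. Write $|x|$
for the Euclidean norm and $\|x\|=\max(|z|,|w|)$. After rescaling, these
\emph{singular charts} are disjoint, contain $\{\|x\|\le3\}$, and satisfy
\begin{equation}\label{eq:nonnode}
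 |a_2-\lambda(x)a_1|\ge c\,(a_1+a_2)\qquad\text{for all }a_1,a_2\ge0.
\end{equation}
For nonzero vectors put $\angle(\xi,\xi')=|\xi\wedge\xi'|/(|\xi||\xi'|)$.
This is a distance on $\PP^1$.

For $s\ge2$, let $\Ds$ be the convex set of positive directed currents
$S$ of mass one with $\|dd^cS\|\le s^{-2}$. Given $S\in\Ds$, we write
\[
 \mu=S\wedge\omega,\qquad \nu(x,r)=\frac{\mu(B(x,r))}{r^2},\qquad
 P_\epsilon=\sup_{x\in M}\int\frac{d\mu(y)}{\dd(x,y)^2+\epsilon^2}.
\]
Decomposing into annuli, we get for $\epsilon\le1$
\begin{equation}\label{eq:P}
 c\le P_\epsilon\le C\sum_{0\le\ell\le\log(1/\epsilon)}\sup_x\nu(x,e^{-\ell}),
\end{equation}
where $\ell$ runs over integers.

\subsection{Self-intersection and density ratios}

\begin{lemma}\label{lem:jensen}
Let $S\in\Ds$. For $y\in M$ and $0<r\le r'\le1$,
\begin{equation}\label{eq:mono}
 \nu(y,r)\le C\nu(y,r')+Cs^{-2}\log(2/r).
\end{equation}
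In particular, $\mu$ has no atoms, and $\nu(y,r)\le C$ for
$r\ge e^{-2s}$. In a singular chart, for $\|y\|\le1$ and
$\epsilon=e^{-s}$,
\begin{equation}\label{eq:jensen}
 \int_{\|x\|\le1}\frac{|x-y|^2\,\angle(v(x),x-y)^2}
 {(|x-y|^2+\epsilon^2)^2}\,d\mu(x)\le C.
\end{equation}
\end{lemma}

\begin{proof}
In coordinates, the Levi form of $g=\log((|x-y|^2+r^2)/r'^2)$ on a
vector $\xi$ is
\[
 \frac{|(x-y)\wedge\xi|^2+r^2|\xi|^2}{(|x-y|^2+r^2)^2}.
\]
We may assume that $r/r'$ is small. Take a cutoff $\chi$ at scale $r'$,
supported in $B(y,r')$ and equal to $1$ on $B(y,cr')$. Then
$|\chi g|\le C\log(2/r)$, and
\[
 dd^c(\chi g)\ge\big(c\,r^{-2}\mathbf 1_{B(y,r)}
 -Cr'^{-2}\mathbf 1_{B(y,r')}\big)\omega.
\]
Since $\pair S{dd^c(\chi g)}\le s^{-2}\sup|\chi g|$, we obtain
\eqref{eq:mono}. For \eqref{eq:jensen}, take $r=\epsilon$, $r'=1$ and a
fixed cutoff equal to $1$ on $\{\|x\|\le2\}$, and keep the first term of
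the Levi form.
\end{proof}

Fix a small $\dd_0>0$. For $x,y\notin E$ with $\dd(x,y)\le\dd_0$, let
$\delta(x,y)$ be the sine of the angle between the complex line $T_x\F$
and the parallel transport of $T_y\F$ along the shortest geodesic. The
next lemma controls the contribution of the singular points to the
self-intersection.

\begin{lemma}\label{lem:angle}
For $S\in\Ds$ and $\epsilon=e^{-s}$,
\[
 \iint_{\dd\le\dd_0}\frac{\delta(x,y)^2}{(\dd(x,y)^2+\epsilon^2)^2}
 \,d\mu(x)\,d\mu(y)\le CP_\epsilon.
\]
\end{lemma}

\begin{proof}
Away from $E$ we have $\delta\le C\dd$, and such a term contributes at
most $CP_\epsilon$. So let $x=(z,w)$ and $y=(z',w')$ lie in the unit
bidisk of a singular chart. The identity
\[
 v(x)\wedge v(y)=\lambda(y)\,x\wedge y+(\lambda(y)-\lambda(x))\,wz'
\]
gives $\delta\le C\angle(x,y)+C|x-y|$. We may therefore replace $\delta$
by $\angle(x,y)$.

Consider first the pairs with $|y|<\epsilon$ or $|x-y|>|y|/2$. For them
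the integrand is at most $C(|x-y|^2+|y|^2+\epsilon^2)^{-2}$. As
$\nu\le C$, its integral in $x$ is at most $C(|y|^2+\epsilon^2)^{-1}$.
Integration in $y$ gives $CP_\epsilon$.

For the other pairs, $|x|$ and $|y|$ are comparable and at least
$\epsilon/2$. By the triangle inequality,
\[
 \angle(x,y)=\frac{|x-y|}{|y|}\,\angle(x,x-y)
 \le\frac{|x-y|}{|y|}\big(\angle(x,v(x))+\angle(v(x),x-y)\big).
\]
So the integrand is at most a constant times
\[
 \frac{\angle(x,v(x))^2}{|x|^2}\cdot\frac1{|x-y|^2+\epsilon^2}
 +\frac1{|y|^2}\cdot
 \frac{|x-y|^2\,\angle(v(x),x-y)^2}{(|x-y|^2+\epsilon^2)^2}.
\]
Integrate the first term in $y$, which gives a factor $CP_\epsilon$, and
then in $x$, using \eqref{eq:jensen} at the origin. Integrate the second
term in $x$, using \eqref{eq:jensen}, and then over $|y|\ge\epsilon$.
Both results are at most $CP_\epsilon$.
\end{proof}

Let $\Delta$ be the Hodge Laplacian of $M$, $G$ its Green operator, and
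$(\cdot,\cdot)$ the $L^2$ product. For a real $(1,1)$-current $R$, put
\[
 R_t=e^{-t\Delta/2}R,\qquad Q_t(R)=\int_MR_t\wedge R_t,\qquad
 \En_t(R)=(G\,dR_t,dR_t).
\]

\begin{lemma}\label{lem:hodge}
Let $S,S_1,S_2\in\Ds$ and $\epsilon=e^{-s}$.
\begin{enumerate}
\item For $e^{-4s}\le t\le1$, we have $\En_t(S)\le C$.
\item If $S=(S_1+S_2)/2$, then $\En_t(S_1-S_2)\le CP_\epsilon/s$ for
some $t\in[e^{-2s},e^{-s}]$.
\item If $S$ is closed, its cohomology class satisfies
$\{S\}^2\le CP_\epsilon/s$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A Hodge identity.}
Let $Z$ be a smooth real $(1,1)$-form with harmonic projection
$Z_\infty$. Define $f=\tr Z$ by $*Z=f\omega-Z$, and write
$[\xi]^2=(G\xi,\xi)$. In $L^2$ norms,
\[
 \int Z\wedge Z=\|f\|^2-\|Z\|^2,\qquad
 \|Z\|^2=\|Z_\infty\|^2+[dZ]^2+[df\wedge\omega-dZ]^2.
\]
The second identity is the Hodge decomposition, with $d^*Z=-*d*Z$.
Multiplication by $\omega$ commutes with $G$ and is isometric on
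$1$-forms. Hence $[df\wedge\omega]^2=\|f\|^2-\|\tr Z_\infty\|^2$, and
\[
 2[dZ]^2=\int Z_\infty\wedge Z_\infty-\int Z\wedge Z
 +2(dGf\wedge\omega,dZ).
\]
As $*(dg\wedge\omega)$ is a constant multiple of $d^cg$, the last term
is a constant multiple of $\int Gf\,dd^cZ$.

Apply this to $Z=R_t$, where $R=S$, or $R=S_1-S_2$ with
$S=(S_1+S_2)/2$. In both cases $\mu_R=R\wedge\omega$ satisfies
$|\mu_R|\le2\mu$. The last term becomes a multiple of
$\pair{dd^cR}{Ge^{-t\Delta}\mu_R}$. The Gaussian bound for the scalar
heat kernel shows that the kernel of $Ge^{-t\Delta}$ is
$O(1/(\dd^2+t))$. So this term is at most $Cs^{-2}P_{\sqrt t}$, which is
$O(1/s)$ by \eqref{eq:P}. Thus, for $e^{-4s}\le t\le1$,
\begin{equation}\label{eq:hodge}
 2\En_t(R)=\int R_\infty\wedge R_\infty-Q_t(R)+O(1/s).
\end{equation}

\emph{The heat kernel.}
By \cite[Theorem~2.30]{BGV}, the kernel of $e^{-t\Delta}$ on forms is
\[
 g_t\cdot\big(\jmath\,\Pi+O(t)\big)+O(t),\qquad
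 g_t=\chi_0(\dd)\,t^{-2}e^{-\dd^2/4t},
\]
uniformly for $0<t\le1$. Here $\chi_0\ge0$ is a cutoff supported in
$\{\dd\le\dd_0\}$, $\jmath$ is a smooth positive function, and $\Pi$ is
parallel transport, which is complex linear since $\omega$ is K\"ahler.
The current $R$ is $\mu_R$ times the positive unit $(1,1)$-form with
kernel $T\F$. After transport, the wedge product of these forms at $x$
and $y$ is $\delta(x,y)^2$ times the volume form. Therefore
\begin{equation}\label{eq:kernel}
 Q_t(R)=\iint g_t\cdot\big(\jmath\,\delta^2+O(t)\big)\,d\mu_R\,d\mu_R+O(t).
\end{equation}

\emph{Conclusion.}
Since $\nu\le C$ at scales above $\sqrt t$, we have
$\iint t\,g_t\,d\mu\,d\mu\le C$. So $Q_t(S)\ge-C$. The harmonic form
$S_\infty$ is bounded in terms of the mass, and (1) follows from
\eqref{eq:hodge}.

Next, $\int_{\epsilon^2}^\infty t^{-k-1}e^{-\dd^2/4t}dt\le
C(\dd^2+\epsilon^2)^{-k}$ for $k=1,2$. By \eqref{eq:kernel} and
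Lemma~\ref{lem:angle},
\[
 \int_{\epsilon^2}^{\epsilon}|Q_t(R)|\,\frac{dt}t\le CP_\epsilon.
\]
This interval has length $s$ for $dt/t$, so $|Q_t(R)|\le CP_\epsilon/s$
at one of its points. If $S$ is closed, then $Q_t(S)=\{S\}^2$, which
gives (3). If $R=S_1-S_2$, then $\pair R\omega=0$. So $R_\infty$ is
primitive and $\int R_\infty\wedge R_\infty\le0$. Now \eqref{eq:hodge}
gives (2).
\end{proof}

\subsection{A flow that contracts leafwise area}

\begin{lemma}\label{lem:flow}
Assume \textup{(H2)}. There is $K\ge1$ with the following property. If
$R$ is an element of $\Ds$ or a difference of two elements, then for
$u\ge0$, $0<t\le1$ and every smooth real $(1,1)$-form $\theta$,
\[
 |\pair R\theta|\le Ce^{-u}\|\theta\|_{C^0}
 +Ce^{Ku}\big(\En_t(R)^{1/2}\|\theta\|_{W^{1,2}}+t\|\theta\|_{C^3}\big).
\]
\end{lemma}

\begin{proof}
\emph{The vector field.}
The positive directed currents of mass one form a weakly compact convex
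set. By (H2), its image under $d$ does not contain $0$. By Hahn--Banach,
there is a smooth real $1$-form $\beta_0$ such that all these currents
take a value at least $1$ on $d\beta_0$. Testing on Dirac currents gives
$d\beta_0\ge\omega$ along leaves. After subtracting an exact form, we may
assume that $\beta_0$ vanishes at the points of $E$.

Let $Y$ be the real vector field on $M\setminus E$, tangent to $\F$,
with $i_Y\omega=\beta_0$ along leaves. In a singular chart, $Y$ is the
real part of a constant times $\beta_0(\bar v)\,v/\|v\|_\omega^2$. The
numerator is smooth and vanishes to order three, while $\|v\|_\omega^2$
is smooth and comparable to $|x|^2$. Hence
\[
 |D^kY|\le C_k\,\dd(\cdot,E)^{1-k},\qquad k\ge0.
\]
In particular, the flow $\Phi_u$ of $-Y$ is complete on $M\setminus E$.
It distorts lengths, and the distance to $E$, by a factor at most
$e^{C|u|}$. Along leaves $\mathcal L_Y\omega=d\beta_0\ge\omega$, so
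\begin{equation}\label{eq:contract}
 0<\Phi_u^*\omega\le e^{-u}\omega\qquad\text{along leaves, for }u\ge0.
\end{equation}

\emph{An approximate primitive.}
Let $\theta'$ be $\theta$ multiplied by a standard cutoff that vanishes
within distance $ce^{-u}$ of $E$ and equals $1$ beyond distance
$2ce^{-u}$. By \eqref{eq:mono},
$|\pair R{\theta-\theta'}|\le Ce^{-u}\|\theta\|_{C^0}$. Put
\[
 \beta=\int_0^u\Phi_{u'}^*(i_Y\theta')\,du'.
\]
This is a smooth form, supported at distance at least $ce^{-Cu}$ from
$E$. Leaves have real dimension two, so Cartan's formula gives
$d\beta=\theta'-\Phi_u^*\theta'$ along them. With \eqref{eq:contract},
\[
 |\pair R{\theta-d\beta}|\le Ce^{-u}\|\theta\|_{C^0}.
\]

Along the orbits involved, the derivatives of $Y$ of order at most four
are $O(e^{Cu})$. The variational equations of the flow are linear in the
highest derivative, with the bounded coefficient $DY$. By Gronwall's
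inequality and induction on the order, the derivatives of $\Phi_{u'}$ of
order at most four are also $O(e^{Cu})$ there. So, for some $K\ge1$,
\[
 \|\beta\|_{W^{1,2}}\le Ce^{Ku}\|\theta\|_{W^{1,2}},\qquad
 \|\beta\|_{C^3}\le Ce^{Ku}\|\theta\|_{C^3}.
\]
Finally, write
$\pair R{d\beta}=\pair{R_t}{d\beta}+\pair R{d\beta-e^{-t\Delta/2}d\beta}$.
By Stokes' theorem, the first term is at most
$C\En_t(R)^{1/2}\|\beta\|_{W^{1,2}}$ in absolute value. The second is at
most $Ct\|\beta\|_{C^3}$.
\end{proof}

From now on, $\gamma=1/(2K+2)$, so that $K\gamma-\frac12=-\gamma$.

\begin{lemma}\label{lem:tube}
Assume \textup{(H2)}. Fix a holomorphic chart $(z,w)$ and a compact
subset $X$ of it. For $S\in\Ds$, $w_0\in\C$ and $1\le\ell\le s$,
\[
 \mu\big(X\cap\{|w-w_0|\le e^{-\ell}\}\big)\le C\ell^{-\gamma},
\]
where $C$ may also depend on the chart and on $X$.
\end{lemma}

\begin{proof}
Take a cutoff $\chi$ equal to $1$ on $X$. Take a smooth nondecreasing
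$h$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. The
form $\theta=\chi\,h(-\ell^{-1}\log|w-w_0|)\,\omega$ satisfies
\[
 \|\theta\|_{C^0}\le C,\qquad\|\theta\|_{W^{1,2}}\le C\ell^{-1/2},\qquad
 \|\theta\|_{C^3}\le Ce^{3\ell}.
\]
Apply Lemma~\ref{lem:flow} to $R=S$, with $t=e^{-4\ell}$ and
$e^u=\ell^\gamma$, and use Lemma~\ref{lem:hodge}(1).
\end{proof}

\subsection{Decay of the density ratios}

\begin{lemma}\label{lem:barrier}
There is $\kappa\in(0,1]$ with the following property. In the singular
chart at $p\in E$, put $\Sigma=\{e^{-3}\le\|x\|\le e^{-2}\}$. For
$S\in\Ds$ and $1\le\ell\le s$,
\[
 \nu(p,e^{-\ell})\le C\ell^{-\kappa/2}
 +C\mu\big(\Sigma\cap\{|zw|\le e^{-\sqrt\ell}\}\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. The functions $a_1=-\log|z|$ and
$a_2=-\log|w|$ are pluriharmonic off the axes. So the Levi form of a
function $\Psi(a_1,a_2)$ on $v$ is $\frac14\mathcal A\Psi$, where
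\[
 \mathcal A=\partial_1^2+2\operatorname{Re}\lambda(x)\,\partial_1\partial_2
 +|\lambda(x)|^2\partial_2^2.
\]
By \eqref{eq:nonnode}, for $a_1,a_2>0$,
\[
 \mathcal A\,\frac{a_1a_2}{a_1+a_2}
 =-\frac{2|a_2-\lambda a_1|^2}{(a_1+a_2)^3}\le-\frac c{a_1+a_2}.
\]
Hence $W=a_1a_2(a_1+a_2)^{\kappa-1}$ satisfies
$\mathcal AW\le(-c+C\kappa)(a_1+a_2)^{\kappa-1}$. Fix $\kappa$ so small
that this is negative in all singular charts.

On $\{\|x\|\le e^{-2}\}$ minus the axes, put
\[
 U_1=-\tfrac12\log(|x|^2+e^{-2\ell}),\qquad U_2=4\ell^{-\kappa}W,\qquad
 U=\widetilde{\min}(U_1,U_2).
\]
Here $\widetilde{\min}$ is a smooth, concave, nondecreasing and Lipschitz
regularization of the minimum, equal to it when the arguments differ by
at least $\frac12$. The function $U$ is superharmonic along leaves. As
$1\le U_1\le\min(a_1,a_2,\ell)$, we have $|U|\le C\ell$.

Where $a_1+a_2\ge\ell$, we have $U_2\ge2\min(a_1,a_2)\ge U_1+2$, so
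$U=U_1$. Thus $U$ extends smoothly across the axes, and
$-dd^cU\ge ce^{2\ell}\omega$ on $B(p,e^{-\ell})$.

On $\Sigma$, the function $U_1$ and the leafwise differentials of
$U_1,a_1,a_2$ are bounded. Since $\min(a_1,a_2)\le3$ there, we also have
\[
 |U_2|+|dU_2|\le C\big((a_1+a_2)/\ell\big)^\kappa
\]
along leaves. It follows that $|U|+|dU|\le C$ along leaves on $\Sigma$.
On the part of $\Sigma$ where $a_1+a_2\le\sqrt\ell$, we have $U=U_2$,
and the bound improves to $C\ell^{-\kappa/2}$.

Take a cutoff $\chi$ equal to $1$ on $\{\|x\|\le e^{-3}\}$ and supported
in $\{\|x\|<e^{-2}\}$. Along leaves,
\[
 -dd^c(\chi U)\ge\big(ce^{2\ell}\mathbf 1_{B(p,e^{-\ell})}
 -C(|U|+|dU|)\mathbf 1_\Sigma\big)\omega.
\]
The integral of the left side against $S$ is at most
$C\ell s^{-2}\le C/\ell$. This proves the lemma.
\end{proof}

\begin{lemma}\label{lem:decay}
Assume \textup{(H2)} and put $\alpha=\gamma\min(\gamma,\kappa)/8$. For
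$S\in\Ds$, $x_0\in M$ and $1\le\ell\le s$, we have
$\nu(x_0,e^{-\ell})\le C\ell^{-\alpha}$.
\end{lemma}

\begin{proof}
Again $\ell$ may be assumed large. Put $j=\ell^{\gamma/4}$.

\emph{Points close to $E$.}
Suppose that $\dd(x_0,p)\le e^{-j}$ with $p\in E$. By \eqref{eq:mono}
and Lemmas~\ref{lem:barrier} and~\ref{lem:tube},
\[
 \nu(x_0,e^{-\ell})\le C\nu(p,e^{1-j})+C/\ell
 \le Cj^{-\min(\gamma,\kappa)/2}=C\ell^{-\alpha}.
\]

\emph{A long flow box.}
Suppose next that $x_0=(z_0,w_0)$ lies in the open unit bidisk of a
singular chart, with $\dd(x_0,E)>e^{-j}$. We may assume
$|z_0|\ge|w_0|$, since otherwise we exchange the coordinates and divide
$v$ by $\lambda$. Then $|z_0|\ge ce^{-j}$.

Let $F(\zeta,\xi)$ be the image of $(z_0,w_0+\xi)$ under the flow of $v$
at complex time $\zeta$. Its first coordinate is $z_0e^\zeta$. So the
largest disk $D(0,\rho_0)$ on which $F(\cdot,0)$ stays in the open unit
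bidisk has radius $\rho_0\le Cj$. Choose $\zeta_0$ with
$|\zeta_0|=\rho_0$ and $\|F(\zeta_0,0)\|=1$.

For a fixed small $b>0$, the map $F(\cdot,0)$ extends to $D(0,\rho)$,
where $\rho=\rho_0+2b$, with values in $\{\|x\|\le2\}$. By Gronwall's
inequality, $F$ is defined on $D(0,\rho)\times D(0,2e^{-\ell/2})$, and
\[
 |F(\zeta,\xi)-F(\zeta,0)|\le e^{Cj}|\xi|\le e^{-\ell/3}.
\]
If two points have the same image under $F$, their $\zeta$ coordinates
differ by an element of $2\pi i\mathbb Z$. Also, $F(\zeta,\cdot)$ is
injective. Thus $F$ is locally biholomorphic and at most $Cj$-to-one.

Take a cutoff $\chi$ supported in $D(0,2)$ and equal to $1$ on $D(0,1)$.
Define a positive measure $m$ on $D(0,\rho)$ by
\[
 \int\psi\,dm=\pair{F^*S}{\chi(e^{\ell/2}\xi)\,\psi(\zeta)\,
 i\,d\zeta\wedge d\bar\zeta}.
\]
The current $F^*S$ is directed by the disks $\xi=\text{const}$. Hence,
for a test function $\psi$, the integral against $m$ of its Laplacian is
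a constant times $\pair S{dd^cF_*(\chi\psi)}$. The Laplacian of $m$ is
therefore a measure of total variation at most $Cjs^{-2}$.

We need two comparisons between $m$ and $\mu$. The map $F$ is injective
over $D(\zeta_0,b)$. It sends this part of the box into the
$e^{-\ell/3}$-neighborhood of a small piece of a plaque, at a fixed
distance from $E$. Lemma~\ref{lem:tube}, used in finitely many fixed
flow boxes, gives
\begin{equation}\label{eq:far}
 m(D(\zeta_0,b))\le C\ell^{-\gamma}.
\end{equation}
Next put $r=Ce^{-\ell}/|z_0|$. A point $(z,w)$ of $B(x_0,e^{-\ell})$ is
$F(\zeta,\xi)$ with $\zeta=\log(z/z_0)\in D(0,r)$ and
$|\xi|\le Ce^{-\ell}$. As $|v|\le C|z_0|$ on that ball,
\begin{equation}\label{eq:near}
 \nu(x_0,e^{-\ell})\le Cr^{-2}m(D(0,r)).
\end{equation}

\emph{Harnack's inequality.}
Write the density of $m$ as $h+q$, with $h$ harmonic on $D(0,\rho)$ and
$q$ the Green potential of the Laplacian of $m$. Since $-h\le q$, the
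function $-h$ lies below the Green potential of a finite positive
measure. Hence $h\ge0$. The Green function is at most
$C\log(2\rho/|\zeta-\zeta'|)$. So the means of $|q|$ over $D(0,r)$ and
over $D(\zeta_0,b)$ are at most $Cjs^{-2}\ell\le Cj/\ell$. By
\eqref{eq:far} and Harnack's inequality,
\[
 h(0)\le(\rho/b)\,h(\zeta_0)\le Cj(\ell^{-\gamma}+j/\ell).
\]
Now \eqref{eq:near} gives
$\nu(x_0,e^{-\ell})\le Cj^2\ell^{-\gamma}\le C\ell^{-\alpha}$.

Finally, let $x_0$ lie outside the unit bidisks of the singular charts.
The same argument applies with $F$ the inverse of a flow-box chart
centered at $x_0$, with $\zeta_0=0$, $\rho=2b$ and $r=Ce^{-\ell}$.
\end{proof}

\subsection{The rate, and the role of closed currents}

\begin{proof}[Proof of Theorem~\ref{B}]
\emph{Comparison of two currents.}
Let $S_1,S_2\in\Ds$ and $R=S_1-S_2$. Lemma~\ref{lem:decay} and
\eqref{eq:P}, applied to $(S_1+S_2)/2$, give
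$P_{e^{-s}}\le Cs^{1-\alpha}$. By Lemma~\ref{lem:hodge}(2), we have
$\En_t(R)\le Cs^{-\alpha}$ for some $t\le e^{-s}$.

Let $\theta$ be real with $\|\theta\|_{C^1}\le1$. Smoothing it at scale
$e^{-s/4}$ yields a form $\tilde\theta$ with
\[
 \|\theta-\tilde\theta\|_{C^0}\le Ce^{-s/4},\qquad
 \|\tilde\theta\|_{C^1}\le C,\qquad\|\tilde\theta\|_{C^3}\le Ce^{s/2}.
\]
Apply Lemma~\ref{lem:flow} to $\tilde\theta$, with
$e^u=s^{\alpha\gamma}$. We obtain
\begin{equation}\label{eq:two}
 |\pair{S_1-S_2}\theta|\le Cs^{-\alpha\gamma}.
\end{equation}

\emph{Existence, uniqueness and speed.}
A nonhyperbolic leaf is the image of an entire curve. Ahlfors' lemma
would then produce a nonzero directed positive closed current, contrary
to (H2). So $H=M\setminus E$. By Jensen's formula,
$\mathcal T_a(r)\,dd^c\tau_r^a$ is a difference of two probability
measures. Thus
\[
 \|dd^c\tau_r^a\|\le2/\mathcal T_a(r),
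\]
which tends to $0$ by Theorem~\ref{C}. Any cluster value $T$ of
$\tau_r^a$ is therefore harmonic of mass one. Such currents belong to
every $\Ds$, so \eqref{eq:two} shows that $T$ is unique.

If $0<\|dd^cS\|\le\frac14$, apply \eqref{eq:two} to $S$ and $T$ with
$s=\|dd^cS\|^{-1/2}$. This gives \eqref{eq:stability} with
\begin{equation}\label{eq:sigma}
 \sigma=\frac{\alpha\gamma}2=\frac{\gamma^2\min(\gamma,\kappa)}{16}.
\end{equation}
For $\|dd^cS\|>\frac14$ the estimate is trivial. Taking $S=\tau_r^a$
gives \eqref{eq:rate}, once $r_a$ is chosen so that
$\mathcal T_a(r)\ge c_0L(r)/2$ for $r>r_a$.

\emph{The projective plane.}
Assume (H1) and that there is no invariant algebraic curve. Suppose that
$S$ is a directed positive closed current of mass one. Then $S\in\Ds$
for all $s$, and in a flow box $S=\int[P_t]\,d\vartheta(t)$.

An atom of $\vartheta$ would give a plaque along which the Lelong number
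is bounded below by a positive constant. By Siu's theorem \cite{Siu},
that plaque would lie in an algebraic curve, with an invariant component.
So $\vartheta$ has no atoms. Hence $\nu(x,r)\to0$ as $r\to0$ for
$x\notin E$, and $\mu$ does not charge the axes in $\Sigma$.
Lemma~\ref{lem:barrier}, which does not use (H2), gives the same limit
for $x\in E$.

Letting $s\to\infty$ in \eqref{eq:mono}, we have
$\nu(y,r)\le C\nu(x,2r')$ whenever $\dd(x,y)\le r'$ and
$r\le r'\le\frac12$. By compactness, $\sup_x\nu(x,r)\to0$. So
$P_{e^{-s}}=o(s)$ by \eqref{eq:P}. Lemma~\ref{lem:hodge}(3) now gives
$\{S\}^2\le0$, which is impossible on $\PP^2$.
\end{proof}

To see that (H2) matters, we take the suspension used in \cite{Chen} and
replace its Diophantine slope by a Liouville one.

\begin{proposition}\label{prop:slow}
Let $\varepsilon(r)>0$ tend to $0$ as $r\to1$. There is a nonsingular
foliation with hyperbolic leaves on a projective surface such that, for
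every harmonic current $T$, every point $a$ and every $N$,
\[
 \limsup_{r\to1}\ \varepsilon(r)^{-1}
 \sup_{\|\theta\|_{C^N}\le1}|\pair{\tau_r^a-T}\theta|=\infty.
\]
\end{proposition}

\begin{proof}
Let $f:X\to A=\C/\mathbb Z[i]$ be a branched covering, with $X$ of genus
at least two. Give $X\times A$ a product K\"ahler form, and let $w$ be
the coordinate on $A$. By nested intervals, choose rationals
$p_j/q_j\in(0,1)$, radii $r_j\to1$ and an irrational number $c$ with
\[
 \varepsilon(r_j)\le q_j^{-j},\qquad |q_jc-p_j|\,L(r_j)\to0.
\]
Let $\F=\ker(dw-c\,df)$. Its leaves cover $X$, so they are hyperbolic.
Put
\[
 e_j=\exp\big(2\pi i\operatorname{Re}(q_jw-p_jf)\big),\qquad
 \theta_j=e_j\,i\,df\wedge d\bar f.
\]
Along leaves, $d(q_jw-p_jf)=(q_jc-p_j)\,df$. So $dd^ce_j$ is a nonzero
constant multiple of $\theta_j$ there, and $\pair T{\theta_j}=0$.

Since $df$ is bounded in the Poincar\'e metric,
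$e_j\circ\phi_a-e_j(a)$ tends to $0$ uniformly on $|\zeta|\le r_j$.
Along leaves, $\omega$ and $i\,df\wedge d\bar f$ are each a positive
multiple of $\wP$ plus $dd^c$ of a smooth function on $X$. By Jensen's
formula, $\pair{\tau_r^a}{i\,df\wedge d\bar f}$ has a positive limit.
Thus $|\pair{\tau_{r_j}^a-T}{\theta_j}|$ stays away from $0$, whereas
$\|\theta_j\|_{C^N}\le C_Nq_j^N$.
\end{proof}

\section{Logarithmic growth for arbitrary singular sets}\label{sec:growth}

Once Lemma~\ref{lem:phi} is available, the argument of \cite{Chen}
applies unchanged.

\begin{proof}[Proof of Theorem~\ref{C}]
Choose $c_0>0$ with $c_0\Theta_0\le\omega$. Pull back
$\wP=dd^c\varphi+\Theta_0$ by $\phi_a$ and integrate against
$\log^+(r/|\zeta|)$. The left side gives $L(r)$. By Jensen's formula,
the first term on the right gives at most $\sup\varphi-\varphi(a)$. The
second gives at most $\mathcal T_a(r)/c_0$. So we may take
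$C_a=c_0(\sup\varphi-\varphi(a))$.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{openproblem}
Does Theorem~\ref{B} hold on K\"ahler surfaces under (H2) alone?
\end{openproblem}

At a linearizable node the Lelong number can be positive \cite{Chen20},
so Lemma~\ref{lem:barrier} has no analogue. At a degenerate singularity,
the proof of Lemma~\ref{lem:angle} breaks down.

\begin{openproblem}
Can one take $\sigma=1$ in \eqref{eq:rate} for generic foliations of
$\PP^2$? Is there a speed for generic foliations by curves of $\PP^n$,
$n\ge3$?
\end{openproblem}

Our exponent depends on the distortion of the flow in
Lemma~\ref{lem:flow}. The restriction to surfaces enters through the
intersection form in Lemma~\ref{lem:hodge}.

\bigskip
\noindent\textbf{Statement on the use of artificial intelligence.}
The proofs and the text of this paper were produced by an AI system.
They have not been refereed.

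\begin{thebibliography}{99}
\bibitem{BGV} N.~Berline, E.~Getzler, M.~Vergne, \emph{Heat kernels and
Dirac operators}, Springer, 1992.
\bibitem{Br} M.~Brunella, \emph{Inexistence of invariant measures for
generic rational differential equations in the complex domain}, Bol.
Soc. Mat. Mexicana (3) \textbf{12} (2006).
\bibitem{Chen20} Z.~Chen, \emph{Directed harmonic currents near
non-hyperbolic linearized singularities}, arXiv:2011.05909.
\bibitem{Chen} Z.~Chen, \emph{Answers to three problems in Dinh-Sibony's
list on holomorphic foliation theory}, arXiv:2610.00228.
\bibitem{DDK} B.~Deroin, C.~Dupont, V.~Kleptsyn, \emph{The dimension of
harmonic currents on foliated complex surfaces}, arXiv:2503.09152.
\bibitem{DK} B.~Deroin, V.~Kleptsyn, \emph{Random conformal dynamical
systems}, Geom. Funct. Anal. \textbf{17} (2007).
\bibitem{DNS12} T.-C.~Dinh, V.-A.~Nguy\^en, N.~Sibony, \emph{Heat
equation and ergodic theorems for Riemann surface laminations}, Math.
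Ann. \textbf{354} (2012).
\bibitem{DNS22} T.-C.~Dinh, V.-A.~Nguy\^en, N.~Sibony, \emph{Unique
ergodicity for foliations on compact K\"ahler surfaces}, Duke Math. J.
\textbf{171} (2022); arXiv:1811.07450.
\bibitem{DS} T.-C.~Dinh, N.~Sibony, \emph{Some open problems on
holomorphic foliation theory}, Acta Math. Vietnam. \textbf{45} (2020).
\bibitem{DuS} N.~Dunford, J.~T.~Schwartz, \emph{Linear operators,
Part~I}, Interscience, 1958.
\bibitem{FS05} J.~E.~Forn\ae ss, N.~Sibony, \emph{Harmonic currents of
finite energy and laminations}, Geom. Funct. Anal. \textbf{15} (2005).
\bibitem{FS10} J.~E.~Forn\ae ss, N.~Sibony, \emph{Unique ergodicity of
harmonic currents on singular foliations of $\PP^2$}, Geom. Funct. Anal.
\textbf{19} (2010).
\bibitem{IY} Yu.~Ilyashenko, S.~Yakovenko, \emph{Lectures on analytic
differential equations}, Amer. Math. Soc., 2008.
\bibitem{Ng1} V.-A.~Nguy\^en, \emph{Directed harmonic currents near
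hyperbolic singularities}, arXiv:1411.6421.
\bibitem{Ng2} V.-A.~Nguy\^en, \emph{Singular holomorphic foliations by
curves I: integrability of holonomy cocycle in dimension 2}, Invent.
Math. \textbf{212} (2018).
\bibitem{Siu} Y.-T.~Siu, \emph{Analyticity of sets associated to Lelong
numbers and the extension of closed positive currents}, Invent. Math.
\textbf{27} (1974).
\bibitem{Sk} H.~Skoda, \emph{Prolongement des courants, positifs,
ferm\'es de masse finie}, Invent. Math. \textbf{66} (1982).
\bibitem{Su} D.~Sullivan, \emph{Cycles for the dynamical study of
foliated manifolds and complex manifolds}, Invent. Math. \textbf{36}
(1976).
\end{thebibliography}
\end{document}
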